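\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{identity}{Identity}
{\theoremstyle{remark}\newtheorem{rem}{Remark}[section]}
\newcommand{\bra}[1]{\langle\,#1\,|}
\newcommand{\ket}[1]{|\,#1\,\rangle}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sG}{\mathsf G}
\newcommand{\Reg}{\operatorname{Reg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\Large\bf On the thermodynamic limit of determinant representations of form factors: exact amplitudes in the massless XXZ case}
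\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We compute the large-size asymptotics of form factors of the spin-$1/2$ XXZ chain in zero magnetic field, including the multiplicative constants. For every $-1<\Delta<1$, we prove that the form factor of the transverse spin between the two ground states of a chain of odd length has the amplitude conjectured by Lukyanov and Zamolodchikov. For $0<\Delta<1$ we obtain Lukyanov's amplitude for the longitudinal spin in the same way. We also show that the overlap of two oppositely twisted states is given by the reciprocal of the Lukyanov--Zamolodchikov one-point function. The proof turns an Izergin determinant into a deformed Gaudin determinant. The amplitude of this determinant satisfies two difference equations in the deformation parameter, and we compute their coefficients exactly from a Schr\"odinger equation.
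\end{abstract}

\section{Introduction}

Determinant representations for scalar products and form factors \cite{Ize87,Sla89,KMT99} are the main route from the integrability of a spin chain to its correlation functions. Kitanine, Maillet, Niccoli and Terras \cite{KMNT} showed, for the antiperiodic XXX chain, that the dressed Vandermonde determinants produced by separation of variables can be rewritten as Izergin and Slavnov determinants. Their aim was to reach a form in which the homogeneous limit, and then the thermodynamic limit, can be taken. The present article concerns the second limit, in the critical regime at zero field, where the answer has long been predicted in closed form.

Consider the XXZ chain with anisotropy $\Delta=\cos\gamma$, $0<\gamma<\pi$, and set
\begin{equation}\label{param}
h=\frac\pi\gamma,\qquad \eta=1-\frac1h,\qquad q=e^{i\gamma},\qquad
\mu=\frac{\sqrt\pi\,\Gamma(\frac{h-1}2)}{2\,\Gamma(\frac h2)} .
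\end{equation}
The staggered parts of the transverse and longitudinal spin correlations are expected to decay with the distance $r$ as $A_xr^{-\eta}$ and $A_zr^{-1/\eta}$ \cite{LP75}. Lukyanov and Zamolodchikov conjectured a formula for the one-point functions of exponential fields in the sine-Gordon model \cite{LZ97}. Combined with results on the XYZ chain, it led to the predictions \cite{LZ97,Luk98,Luk99,LT03}
\begin{align}
A_x&=\frac{1}{2(1-\eta)^2}\Big(\frac\mu\pi\Big)^{\eta}
\exp\left\{-\int_0^\infty\!\Big(\frac{\sinh\eta t}{\sinh t\,\cosh(1-\eta)t}-\eta e^{-2t}\Big)\frac{dt}t\right\},\label{Ax}\\
A_z&=\frac{8}{\pi^2}\Big(\frac\mu\pi\Big)^{1/\eta}
\exp\left\{\int_0^\infty\!\Big(\frac{\sinh(2\eta-1)t}{\sinh\eta t\,\cosh(1-\eta)t}-\frac{2\eta-1}{\eta}e^{-2t}\Big)\frac{dt}t\right\}.\label{Az}
\end{align}
These constants express the normalization of the lattice spins in terms of conformal fields. On a ring of $L$ sites, the same prediction says that the squared form factors between the lowest states behave as $\frac12A_x(2\pi/L)^\eta$ and $\frac12A_z(2\pi/L)^{1/\eta}$. This is how amplitudes are defined in the form factor approach \cite{KKMST11,SPCI12}.

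The predictions agree with the free-fermion value \cite{McC68} and with numerical data \cite{HF98,SPCI12}. To our knowledge they have not been derived from the Hamiltonian for generic $\Delta$, even heuristically. In a non-zero field the Bethe roots fill a bounded interval, and the amplitudes are expressed through Fredholm determinants \cite{KKMST09}. In zero field the roots spread over the whole line. The two-spinon form factors of the XXX chain were recovered in this setting in \cite{KK19}, and the scaling of the norms of Bethe states was conjectured in \cite{KL19}. On the rigorous side, probabilistic methods have recently given power-law bounds on the transverse correlation in part of the critical regime; see \cite{Rya26} and the account of the literature given there.

We prove the finite-size form of \eqref{Ax} for all $-1<\Delta<1$, and that of \eqref{Az} for $0<\Delta<1$. We also recover the Lukyanov--Zamolodchikov function itself, with its continuous charge, from an overlap of twisted states. The precise statements are in Theorem~\ref{main}. They concern form factors on a ring. We do not prove the asymptotics of the two-point functions of the infinite chain, and the point $\Delta=1$ is not covered.

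The method is as follows. We take matrix elements between a Bethe state and its image under spin reversal. They are Izergin determinants, and a trigonometric version of the identities of \cite{KMNT} turns them into special values of a one-parameter deformation $\cG_L(\alpha)$ of the Gaudin determinant. A shift of $\alpha$ by $2/h$ is a perturbation of rank one. At large $L$ this yields two difference equations for the amplitude of $\cG_L(\alpha)$, whose coefficients depend only on the Bethe roots near the two ends of the Fermi zone. These roots converge to the spectrum of an anharmonic oscillator, and the coefficients are computed from its Green function.

Several ingredients come from earlier work. The non-linear integral equation for the roots is that of \cite{KBP91,DdV95}, and its relation to a Schr\"odinger equation was discovered in \cite{DT99,BLZ01}. The deformed kernel appears in \cite{BG09,BJMS10}. Jimbo, Miwa and Smirnov \cite{JMS11} used it to study ratios of one-point functions with shifted charges, taking the normalization from conformal field theory. Determining an amplitude from two incommensurate shifts is Teschner's argument \cite{Tes95}.

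The article is organized as follows. In section 2 we introduce the model and state the results. Section 3 contains the determinant representations. In section 4 we take their thermodynamic limit and derive the difference equations. Their coefficients are computed in section 5, and the equations are solved in section 6. The properties of the Bethe roots are proved in Appendix A.

\section{The massless XXZ chain with twisted boundary conditions}

\subsection{The model}

We consider the Hamiltonian
\begin{equation}\label{Ham}
H=\sum_{n=1}^L\big(\sigma^x_n\sigma^x_{n+1}+\sigma^y_n\sigma^y_{n+1}+\Delta\,\sigma^z_n\sigma^z_{n+1}\big)
\end{equation}
with a twist of angle $\phi$ around the $z$ axis on the bond $(L,1)$. Write $[\lambda]=2\sinh\lambda$. The monodromy matrix, with entries $A,B,C,D$, is the ordered product over the sites of
\[
\begin{pmatrix}[\lambda+i\gamma\sigma_n^z/2]&[i\gamma]\,\sigma_n^-\\ [i\gamma]\,\sigma_n^+&[\lambda-i\gamma\sigma_n^z/2]\end{pmatrix}.
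\]
Up to constants, $H$ is the logarithmic derivative at $\lambda=i\gamma/2$ of the transfer matrix $\mathcal T_\kappa=\kappa A+\kappa^{-1}D$, where $\kappa=e^{-i\phi/2}$. The states $\ket{\!\Uparrow}$ and $\ket{\!\Downarrow}$ have all spins up and all spins down, and $\Gamma^x=\prod_n\sigma_n^x$ is the spin reversal. We put $a(\lambda)=[\lambda+i\gamma/2]^L$ and $d(\lambda)=[\lambda-i\gamma/2]^L$.

We work with $N$ down spins in one of two situations, to each of which we attach two numbers $\nu_\pm$:
\begin{itemize}
\item the \emph{odd case}: $L=2N+1$, $\phi=\pi$, and $\nu_\pm=\eta/2$;
\item the \emph{even case}: $L=2N$, $0\le\phi\le\pi$, $\phi<2\pi\eta$, and $\nu_\pm=\pm\phi/2\pi$.
\end{itemize}
In the odd case, conjugation by $\prod_n\sigma^z_{2n}$ turns \eqref{Ham} into the periodic Hamiltonian with ferromagnetic transverse couplings, which is the convention of \cite{Luk98}.

\subsection{The Bethe roots}

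We use the transform $\hat f(\zeta)=\int_{\mathbb R}e^{-\zeta\theta}f(\theta)\,d\theta$, and denote a kernel and the convolution with it by the same letter. Put $x=e^{2\theta/h}$. For $|\vartheta|<\pi$ and $0<\Re\zeta<2/h$,
\begin{equation}\label{basic}
\int_{\mathbb R}\frac{x\,e^{-\zeta\theta}}{x+e^{-i\vartheta}}\,d\theta=\frac{\pi h\,e^{i\vartheta h\zeta/2}}{2\sin(\pi h\zeta/2)} .
\end{equation}
We introduce
\begin{equation}\label{Kdef}
K_\alpha(\theta)=\frac1{i\pi h}\left(\frac{e^{i\pi\alpha}x}{x-q^2}-\frac{e^{-i\pi\alpha}x}{x-q^{-2}}\right),\quad
k_\alpha=K_\alpha(+\infty)=\frac{2\sin\pi\alpha}{\pi h},\quad
s_\alpha(\theta)=\frac{e^{\alpha\theta}}{2\pi\cosh\theta}.
\end{equation}
Then $\hat s_\alpha(\zeta)=1/(2\cos\frac\pi2(\zeta-\alpha))$, and \eqref{basic} gives
\begin{equation}\label{symbol}
\sigma_\alpha(\zeta):=1+\hat K_\alpha(\zeta)=\frac{2\cos\frac\pi2(\zeta-\alpha)\,\sin\frac\pi2\big((h-1)\zeta+\alpha\big)}{\sin\frac\pi2h\zeta}.
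\end{equation}
The function $K_0$ is the usual even kernel of the Bethe equations. Its integral is $2\eta-1$.

Given real numbers $\theta_1<\dots<\theta_N$, let $\lambda_j=\theta_j/h$ and $Q(\lambda)=\prod_j[\lambda-\lambda_j]$. The counting function $z$ is the continuous function defined by
\begin{equation}\label{zdef}
e^{iz(h\lambda)}=\kappa^{-2}\,\frac{d(\lambda)\,Q(\lambda+i\gamma)}{a(\lambda)\,Q(\lambda-i\gamma)},\qquad z(-\infty)=-2\pi\nu_- .
\end{equation}
It satisfies $z(+\infty)=2\pi(N+\nu_+)$, so the reflection $\theta\to-\theta$ exchanges $\nu_-$ and $\nu_+$.

\begin{proposition}\label{roots}
For $L$ large enough, the Bethe equations
\begin{equation}\label{BE}
z(\theta_j)=\pi(2j-1),\qquad 1\le j\le N,
\end{equation}
have a real solution obtained by continuation in $(\gamma,\phi)$ from the free-fermion point $\gamma=\pi/2$. For this solution $z'(\theta_j)>0$, and $z$ takes values in $\pi+2\pi\mathbb Z$ at no other real point. The vector
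\[
\ket\Psi=B(\lambda_1)\cdots B(\lambda_N)\ket{\!\Uparrow}
\]
is non-zero. In the odd case, and in the even case with $\phi=0$, it is the ground state of $H$ in its sector.
\end{proposition}

The proof is given in Appendix A.

\subsection{Statement of the results}

The form factors that we study are
\begin{equation}
\cF(\mathcal O)=\frac{|\bra\Psi\Gamma^x\,\mathcal O\ket\Psi|}{\langle\,\Psi\,|\,\Psi\,\rangle}.
\end{equation}
In the odd case, $\ket\Psi$ and $\Gamma^x\ket\Psi$ are the ground states of total spin $\pm\frac12$. In the even case they are the continuations of the periodic ground state to the twists $\pm\phi$. At $\phi=\pi$ they are eigenstates of the same transfer matrix with opposite eigenvalues, like the states $\ket{Q_{\pm\tau}}$ of \cite{KMNT}.

\begin{theorem}\label{main}
The following asymptotics hold as $L\to\infty$, in the sense that the ratio of the two sides tends to $1$.
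\begin{enumerate}
\item In the odd case, for every $-1<\Delta<1$,
\begin{equation}\label{res-x}
\cF(\sigma_n^-)^2\sim\frac{A_x}2\Big(\frac{2\pi}L\Big)^{\eta}.
\end{equation}
\item In the even case, for every $-1<\Delta<1$ and $\phi=\pi\alpha$ with $0\le\alpha<\min(1,2\eta)$,
\begin{equation}\label{res-o}
\cF(1)\sim\Big(\frac{2\mu}{L}\Big)^{\frac{\alpha^2}{2\eta}}
\exp\left\{-\int_0^\infty\!\Big(\frac{\sinh^2\alpha t}{2\sinh t\,\sinh\eta t\,\cosh(1-\eta)t}-\frac{\alpha^2}{2\eta}e^{-2t}\Big)\frac{dt}t\right\}.
\end{equation}
\item In the even case, for $0<\Delta<1$ and $\phi=\pi$,
\begin{equation}\label{res-z}
\cF(\sigma_n^z)^2\sim\frac{A_z}2\Big(\frac{2\pi}L\Big)^{1/\eta}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{rem}
The right-hand side of \eqref{res-o} is the reciprocal of the expression given in \cite{LZ97} for $\langle e^{ia\varphi}\rangle$, at $\beta^2=\eta$, $2a\beta=\alpha$ and soliton mass $2L/\pi$. At $\Delta=0$ it reduces to the known free-fermion overlap, which is $(\pi/L)^{\alpha^2}$ times the product of the Barnes functions at $1+\alpha$ and $1-\alpha$.
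\end{rem}

\section{Determinant representations for the form factors}

In this section we express the three form factors through one family of determinants.

\subsection{A deformation of the Gaudin determinant}

We attach to the Bethe roots the measure $w=\sum_jw_j\delta_{\theta_j}$, with $w_j=2\pi/z'(\theta_j)$, and set
\begin{equation}
\cG_L(\alpha)=\det_N\big[\delta_{jk}+K_\alpha(\theta_j-\theta_k)\,w_k\big].
\end{equation}
This function of $\alpha$ has period $2$. When it does not vanish, we denote by $y_\alpha$ the solution of
\begin{equation}\label{lin}
y_\alpha+K_\alpha(w\,y_\alpha)=1 .
\end{equation}
We denote by $\bar y_\alpha$ the same function for the reflected roots $-\theta_j$. Reflecting the roots does not change $\cG_L$, as one sees by transposition.

\begin{identity}\label{id-shift}
If $\cG_L(\alpha)\,\cG_L(-\alpha)\neq0$, then
\begin{equation}
y_\alpha(-\theta)=\frac{\cG_L(\alpha+2/h)}{\cG_L(\alpha)}\;\bar y_{-\alpha}(\theta).
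\end{equation}
\end{identity}

\begin{proof}
From \eqref{Kdef} we have $K_\alpha(\theta)-k_\alpha=e^{-2\theta/h}K_{\alpha+2/h}(\theta)$. Up to a conjugation, the matrix for $\alpha+2/h$ is therefore a rank one perturbation of the matrix for $\alpha$. The ratio of the determinants is $r=1-k_\alpha\sum_jw_jy_\alpha(\theta_j)$. We also have $K_\alpha(-\theta)=k_\alpha+K_{-\alpha}(\theta)$. Hence $y_\alpha(-\theta)$ solves the reflected equation with kernel $K_{-\alpha}$ and right-hand side $r$.
\end{proof}

\subsection{From the Izergin determinant to the deformed Gaudin determinant}

Write $f^\pm(\lambda)=f(\lambda\pm i\gamma/2)$, $\cD f=af^--df^+$ and $V(v)=\prod_{i<j}[v_j-v_i]$. The next formula is a trigonometric form of the relation between Izergin and dressed Vandermonde determinants used in \cite{Kos12,Gar14,KMNT}.

\begin{identity}\label{id-Ize}
With $e_m(\lambda)=e^{(2m-L)\lambda}$, $1\le m\le L$,
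\begin{equation}
\bra{\Downarrow\!}B(v_1)\cdots B(v_L)\ket{\!\Uparrow}=\pm\frac{\det_L[(\cD e_m)(v_i)]}{V(v)} .
\end{equation}
\end{identity}

\begin{proof}
Introduce inhomogeneities $\xi_j$. By Izergin's formula \cite{Ize87}, the left-hand side is
\[
\pm\frac{\prod_ia(v_i)d(v_i)}{V(v)V(\xi)}\,\det_L\frac{[i\gamma]}{[v_i-\xi_j+i\gamma/2]\,[v_i-\xi_j-i\gamma/2]} .
\]
After multiplication by $a(v_i)d(v_i)$, the matrix element equals $(\cD R_j)(v_i)$, where $R_j(\lambda)=e^{\lambda-\xi_j}\prod_{k\ne j}[\lambda-\xi_k]$. Evaluation at the points $\xi_i$ shows that the $R_j$ have determinant $\pm e^{-\sum\xi_j}V(\xi)$ in the basis $e_m$. We then let $\xi_j\to0$.
\end{proof}

\begin{theorem}\label{detrep}
Let $X=\exp\sum_j\lambda_j$. In the even case,
\begin{equation}\label{rep-e}
\cF(1)=X^{2}\,\frac{|\cG_L(\phi/\pi)|}{\cG_L(0)}=X^{-2}\,\frac{|\cG_L(-\phi/\pi)|}{\cG_L(0)},\qquad
\cos\tfrac\phi2\;\cF(\sigma^z_n)=\sin\tfrac\phi2\;\cF(1).
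\end{equation}
In the odd case, if $\cG_L(\eta)\ne0$,
\begin{equation}\label{rep-o}
\cF(\sigma^-_n)=2\sin\frac\gamma2\;\left|\frac{\cG_L(\eta)}{\cG_L(0)}\int_{\mathbb R}s_\eta(-\theta)\,y_\eta(\theta)\,(d\theta-w)\right| .
\end{equation}
\end{theorem}

\begin{proof}
For real $\lambda$ one has $B(\lambda)^\dagger=-C(\lambda)$, so that $\bra\Psi\Gamma^x=\pm\bra{\Downarrow\!}\prod_jB(\lambda_j)$. Let $\Pi=\prod_j|Q(\lambda_j-i\gamma)|$. The Gaudin--Korepin formula \cite{Kor82} reads
\begin{equation}\label{norm}
\langle\,\Psi\,|\,\Psi\,\rangle=\frac{\Pi}{V(\lambda)^2}\prod_{j}\frac{\pi h\,|a(\lambda_j)|^2}{w_j}\;\cG_L(0).
\end{equation}
By translation invariance the site $n$ is irrelevant. The solution of the inverse problem \cite{KMT99} gives $\sigma^-_1=B\,\mathcal T_\kappa^{-1}$ up to a phase, and $\sigma^z_1=(\kappa A-\kappa^{-1}D)\mathcal T_\kappa^{-1}$, with all operators taken at $i\gamma/2$.

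Let $\epsilon=L-2N$. We apply Identity~\ref{id-Ize} to the $\lambda_j$, to $N$ further points which will tend to the $\lambda_j$, and, if $\epsilon=1$, to the point $i\gamma/2$. Put
\[
f_0=1,\qquad f_k=\frac{e^{\lambda-\lambda_k}}{[\lambda-\lambda_k]}\quad(k\ge1),\qquad U_k=e^{\epsilon\lambda}Qf_k .
\]
Following the method of \cite{KMNT}, we replace the basis $e_m$ by the two families
\[
Q^-U_k^+\quad(1\le k\le N),\qquad \kappa Q^-U_k^+-\kappa^{-1}Q^+U_k^-\quad(1-\epsilon\le k\le N).
\]
For $\epsilon=0$, evaluation at the points $\lambda_j\pm i\gamma/2$ shows that this change of basis has a determinant of modulus $\Pi\,V(\lambda)^2X^{-2}$. For $\epsilon=1$, only the function with $k=0$ contains $e_1$. Its coefficient contributes an additional factor of modulus $2X^2\cos\frac\gamma2$, and $X=1$ by the symmetry of the roots.

The images under $\cD$ of the first family, evaluated at the $\lambda_j$, form a diagonal matrix. Its determinant has modulus $\Pi\,V(\lambda)^2\prod_j|a(\lambda_j)|$. The images of the second family are
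\begin{equation}\label{image}
\kappa\,e^{\epsilon\lambda}a(\lambda)Q(\lambda)Q(\lambda-i\gamma)
\Big\{(1+e^{iz})f_k(\lambda)-e^{i\pi\alpha}f_k(\lambda-i\gamma)-e^{iz-i\pi\alpha}f_k(\lambda+i\gamma)\Big\},
\end{equation}
where $e^{i\pi\alpha}=\kappa^{-2}q^{-\epsilon}$. Thus $\alpha=\phi/\pi$ in the even case and $\alpha=\eta$ in the odd case. By the Bethe equations \eqref{image} vanishes at the $\lambda_j$, so the matrix is block triangular. The factors $Q$ in the second block cancel against $V(v)$. At $\lambda=\lambda_j$ the brace equals $-i\pi h\big(\delta_{jk}/w_j+K_\alpha(\theta_j-\theta_k)\big)$ for $k\ge1$, and $-i\pi hk_\alpha$ for $k=0$.

In the even case, division by \eqref{norm} gives the first expression for $\cF(1)$. The second follows by reflecting the roots, which changes $\phi$ into $-\phi$ and preserves the modulus of the Izergin determinant. Next, $\bra\Psi\Gamma^x$ is a left eigenvector of $\mathcal T_{1/\kappa}$ with the eigenvalue $\tau$ that $\mathcal T_\kappa$ has on $\ket\Psi$. For $0<\phi<\pi$ the matrix elements of $A$ and of $D$ therefore both equal $\tau\bra\Psi\Gamma^x\ket\Psi/(\kappa+\kappa^{-1})$. This gives the relation for $\sigma^z_n$, which extends to the endpoints by continuity.

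In the odd case, the prefactor of the row $\lambda=i\gamma/2$ cancels against $\tau(i\gamma/2)$. Since $e^{iz}=0$ at this point, the Schur complement with respect to this row and the column $k=0$ gives
\[
\cF(\sigma_n^-)=\frac{|\cG_L(\eta)|}{2\cos\frac\gamma2\;\cG_L(0)}\,\Big|1-e^{i\pi\eta}-k_\eta\sum_jw_jy_\eta(\theta_j)\,\varrho(-\theta_j)\Big|,\qquad
\varrho(\theta)=\frac x{x-q^{-1}}-\frac{e^{i\pi\eta}x}{x-q}.
\]
By \eqref{basic}, $\varrho=-i\pi h\,e^{i\pi\eta/2}(1+K_\eta)s_\eta$. By \eqref{lin}, $(1+K_\eta)(wy_\eta)=1-(1-w)y_\eta$. The contribution of the constant $1$ cancels $1-e^{i\pi\eta}$, and what remains is \eqref{rep-o}.
\end{proof}

\section{Thermodynamic limit of the determinants}

Put $\ell=\log2L$. The Bethe roots fill the interval $[-\ell,\ell]$, and $w$ is very close to the Lebesgue measure except near the two ends. In this section we show that the amplitude of $\cG_L(\alpha)$ exists and satisfies two difference equations governed by these ends. From now on the lattice measure is denoted by $w_L$.

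\subsection{The edge of the Fermi zone}

Let $|\nu|\le\frac12$ and $|\nu|<\eta$. An \emph{edge configuration} with parameter $\nu$ is a sequence $\theta_1<\theta_2<\cdots$ such that, with $n(\theta)=\#\{j:\theta_j\le\theta\}$, the function $b=n-e^\theta/2\pi$ is bounded and
\begin{equation}\label{edge}
z:=e^\theta-2\pi\nu-2\pi K_0b\qquad\text{satisfies}\qquad|z-2\pi n|\le\pi .
\end{equation}
In particular $z(\theta_j)=\pi(2j-1)$. We set again $w=\sum_j2\pi\delta_{\theta_j}/z'(\theta_j)$.

Fix $\delta>0$ small compared with $\min(1,h-1)$. For $c\ge0$, let $\cX_c$ be the space of holomorphic functions on the strip $|\Im\theta|<2\delta$ which are $O(1+e^{c\Re\theta})$. Let $\mathbf 1_+$ and $\mathbf 1_L$ be the Lebesgue measures on $[0,\infty)$ and on $[-\ell,\ell]$.

\begin{proposition}\label{edgeprop}
There is a unique edge configuration with parameter $\nu$. It has $z'(\theta_j)>0$ and the following properties.
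\begin{enumerate}
\item On holomorphic functions on the strip, $w-\mathbf 1_+$ is represented by a complex measure $m$. This measure is supported in $\{\Re\theta\ge-C,\ |\Im\theta|\le\delta\}$, and $|m|$ has exponential moments of all orders.
\item Similarly $w_L-\mathbf 1_L=m_L^-+m_L^+$. After translation by $\ell$, the roots and the counting function converge to those of the edge configuration $\nu_-$. The measure $m_L^-$ then converges weakly to $m$, and the bounds of the first item hold uniformly in $L$. The same is true of $m_L^+$ and $\nu_+$ after reflection.
\item The operator $1+K_0w$ is injective on $\cX_c$ for small $c\ge0$.
\item The functional $m$ is continuous in $(\gamma,\nu)$ and real analytic in $\nu$ for $|\nu|<\min(\frac12,\eta)$.
\end{enumerate}
\end{proposition}

This is also proved in Appendix A.

\subsection{Existence of the amplitude}

Let $J=(-\eta,2-\eta)$. For $\alpha\in J$ we can choose $c$ with
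\begin{equation}\label{cstrip}
\max\Big(0,\ \alpha-1,\ \frac{-\alpha}{h-1}\Big)<c<\min\Big(\frac2h,\ \alpha+1,\ \frac{2-\alpha}{h-1}\Big).
\end{equation}
On the line $\Re\zeta=c$ the three trigonometric factors of \eqref{symbol} have positive real part. The logarithm of $\sigma_\alpha$ formed from their principal logarithms tends to $0$ at both ends of the line. Hence the symbol of the kernel $e^{-c\theta}K_\alpha(\theta)$ has no zero and has winding number zero. This remains true for complex $\alpha$ close to $J$.

We use three classical facts about a smooth, exponentially decaying kernel $k$ with such a symbol \cite[Chapters 9 and 10]{BS06}.
\begin{itemize}
\item The Wiener--Hopf operator $1+k$ on a half-line is invertible on $L^2$ and on $L^\infty$.
\item Its truncations to $[0,T]$ are uniformly invertible on $L^2$ for large $T$. Their inverses converge strongly, together with their adjoints.
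\item Their determinants are asymptotic to $\exp\big(T\,l(0)+\int_0^\infty\theta\,l(\theta)l(-\theta)\,d\theta\big)$, where $\hat l=\log(1+\hat k)$ (the Kac--Akhiezer formula).
\end{itemize}
These statements are locally uniform in parameters. In our case
\[
\partial_\alpha l(0)=\frac1{4i}\int_{c-i\infty}^{c+i\infty}\Big(\tan\frac\pi2(\zeta-\alpha)+\cot\frac\pi2\big((h-1)\zeta+\alpha\big)\Big)d\zeta=\frac{1-h\alpha}{2(h-1)} .
\]
To see this, move each term to the vertical line on which it is odd; only the horizontal segments at infinity contribute. The variation of $l(0)$ between $0$ and $\alpha$ is therefore
\begin{equation}
g(\alpha)=\frac{\alpha\,(2-2\eta-\alpha)}{4\eta}.
\end{equation}

Let $\cR=(1+K_\alpha\mathbf 1_+)^{-1}K_\alpha$, and define
\begin{equation}\label{Fred}
E(\alpha,\nu)=\sum_{n\ge0}\frac1{n!}\int\det_n[\cR(t_i,t_j)]\,dm(t_1)\cdots dm(t_n).
\end{equation}
After conjugation by $e^{c\theta}$, the kernel $\cR$ is bounded and holomorphic on the product of two strips. The series converges by Hadamard's inequality, and it is holomorphic in $\alpha$ near $J$.

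We have $1+K_\alpha w=(1+K_\alpha\mathbf 1_+)(1+\cR m)$, so this operator is invertible on $\cX_c$ exactly when $E(\alpha,\nu)\ne0$. By Proposition~\ref{edgeprop}, $E(0,\nu)\neq0$. The zeros of $E$ in $\alpha$ are thus isolated. Away from them we set
\begin{equation}
Y_{\alpha,\nu}=(1+K_\alpha w)^{-1}1\in\cX_c .
\end{equation}

\begin{proposition}\label{limit}
The limit
\begin{equation}\label{Cdef}
\cC(\alpha)=\lim_{L\to\infty}(2L)^{-2g(\alpha)}\,\frac{\cG_L(\alpha)}{\cG_L(0)}
\end{equation}
exists locally uniformly in a complex neighbourhood of $J$. It is continuous in $(\gamma,\phi)$, and it equals $E(\alpha,\nu_-)E(\alpha,\nu_+)$ times a non-vanishing function. If $\cC(\alpha)\ne0$, then $y_\alpha(\theta-\ell)$ is bounded in $\cX_c$ and converges locally uniformly to $Y_{\alpha,\nu_-}(\theta)$.
\end{proposition}

\begin{proof}
Conjugate all kernels by $e^{c\theta}$, and let $\cR_L=(1+K_\alpha\mathbf 1_L)^{-1}K_\alpha$. On the Hardy space of the strip,
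\begin{equation}\label{factor}
1+K_\alpha w_L=(1+K_\alpha\mathbf 1_L)\big(1+\cR_L(m_L^-+m_L^+)\big),
\end{equation}
and each factor differs from the identity by a trace class operator. The determinant of the first factor is given by the Kac--Akhiezer formula with $T=2\ell$.

For the second factor we write
\[
\cR_L=K_\alpha-K_\alpha\mathbf 1_L(1+\mathbf 1_LK_\alpha\mathbf 1_L)^{-1}\mathbf 1_LK_\alpha .
\]
This kernel is bounded uniformly in $L$. By the strong convergence of the inverses, it tends to the half-line kernel when both arguments are near the same end. It tends to $0$ when they are near opposite ends. By Proposition~\ref{edgeprop} and Hadamard's inequality, the Fredholm series of the second factor converges to $E(\alpha,\nu_-)E(\alpha,\nu_+)$; at the right end we use a reflection and a transposition. This proves \eqref{Cdef}. The continuity follows from that of $m$.

If $\cC(\alpha)\neq0$, the series for the first Fredholm minor shows that the inverse of the second factor in \eqref{factor} is uniformly bounded. Thus $y_\alpha(\theta-\ell)$ is bounded in $\cX_c$. Any limit point solves $(1+K_\alpha w)Y=1$, and so equals $Y_{\alpha,\nu_-}$.
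\end{proof}

\subsection{Two difference equations}

We define the moment
\begin{equation}\label{Mdef}
M(\alpha,\nu;\zeta)=\int_{\mathbb R}e^{-\zeta\theta}\,Y_{\alpha,\nu}\,(d\theta-w):=\int_{-\infty}^0e^{-\zeta\theta}\,Y_{\alpha,\nu}\,d\theta-\int e^{-\zeta\theta}\,Y_{\alpha,\nu}\,dm .
\end{equation}
It converges for $\Re\zeta<0$. Since $Y_{\alpha,\nu}=1+O(e^{2\theta/h})$ at $-\infty$, it continues to $\Re\zeta<2/h$, with a single pole at $\zeta=0$. Transforming the equation for $Y_{\alpha,\nu}$ in the strip $c<\Re\zeta<2/h$ gives
\begin{equation}\label{MW}
M(\alpha,\nu;\zeta)=-\sigma_\alpha(\zeta)\sum_jw_jY_{\alpha,\nu}(\theta_j)\,e^{-\zeta\theta_j}.
\end{equation}
We need the values of $M$ at two zeros of $\sigma_\alpha$, where the continuation of the series in \eqref{MW} has poles:
\begin{equation}
\begin{aligned}
M_1(\alpha,\nu)&=M\Big(\alpha,\nu;\frac{-\alpha}{h-1}\Big)&&\text{for }-\eta<\alpha<\eta,\\
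M_2(\alpha,\nu)&=M(\alpha,\nu;\alpha-1)&&\text{for }\eta\le\alpha<2-\eta .
\end{aligned}
\end{equation}
Both are meromorphic functions of $\alpha$.

\begin{proposition}\label{shift}
The amplitude satisfies
\begin{align}
\cC(\alpha+2-2\eta)\,M_1(-\alpha,\nu_+)&=-\,\cC(\alpha)\,M_1(\alpha,\nu_-),&&-\eta<\alpha<\eta,\label{sh1}\\
\cC(\alpha-2\eta)\,M_2(2-\alpha,\nu_+)&=-\,\cC(\alpha)\,M_2(\alpha,\nu_-),&&\eta<\alpha<2-\eta.\label{sh2}
\end{align}
\end{proposition}

\begin{proof}
In the first case put $\zeta=-\alpha/(h-1)$, $\bar\alpha=-\alpha$ and $\alpha'=\alpha+2-2\eta$. In the second case put $\zeta=\alpha-1$, $\bar\alpha=2-\alpha$ and $\alpha'=\alpha-2\eta$. In both cases $\bar\alpha,\alpha'\in J$, $|\zeta|<1/h$, and
\[
\bar\alpha\equiv-\alpha,\quad\alpha'\equiv\alpha+2/h\pmod 2,\qquad g(\alpha')-g(\alpha)=\zeta .
\]
It is enough to treat those $\alpha$ for which $\zeta\,\cC(\alpha)\,\cC(\bar\alpha)\neq0$.

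Formula \eqref{MW} also holds on the lattice, with both tails of the integral defined by analytic continuation. There the sum is finite. Since $\sigma_\alpha(\zeta)=0$, we get the exact relation
\[
\int_{\mathbb R}e^{-\zeta\theta}\,y_\alpha(\theta)\,(d\theta-w_L)=0 .
\]
We split the measure into a left part, $d\theta|_{\theta<-\ell}-m_L^-$, and a right part. In the right part we use Identity~\ref{id-shift}. Proposition~\ref{limit}, applied to $y_\alpha$ and to $\bar y_{\bar\alpha}$, then gives
\[
e^{\zeta\ell}\big(M(\alpha,\nu_-;\zeta)+o(1)\big)+\frac{\cG_L(\alpha')}{\cG_L(\alpha)}\,e^{-\zeta\ell}\big(M(\bar\alpha,\nu_+;-\zeta)+o(1)\big)=0 .
\]
By \eqref{Cdef}, the ratio of determinants is $e^{2\zeta\ell}\big(\cC(\alpha')/\cC(\alpha)+o(1)\big)$. The result follows.
\end{proof}

\section{Correspondence with a Schr\"odinger equation}

In this section we compute $M_1$ and $M_2$. Until Theorem~\ref{moments} we assume that $h$ is irrational and that $0<\nu<\min(\frac12,\eta)$.

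\subsection{The edge configuration as a spectrum}

Consider the equation
\begin{equation}\label{ODE}
-\psi''(t)+\big(e^{ht}-x\,e^{(h-1)t}+p^2\big)\psi(t)=0,\qquad p=\frac{h\nu}2 .
\end{equation}
In the variable $e^{(h-1)t/2}$ it becomes the radial Schr\"odinger equation with a power potential of degree $2/(h-1)$. In this section $x$ and $\theta$ are related by
\[
e^\theta=\frac{4\mu}h\,x^{h/2}=2\int_{-\infty}^{\log x}\sqrt{xe^{(h-1)t}-e^{ht}}\;dt .
\]
We recall the classical properties of this equation that we need \cite{Olv74,Sib75,DT99,BLZ01}. We write $W(f,g)=fg'-f'g$.

\begin{enumerate}
\item There are solutions $\chi_\pm$ equal to $e^{\pm pt}$ times an entire series in $e^{ht}$ and $xe^{(h-1)t}$ with constant term $1$. We put $\chi=\chi_+$.
\item Let $\Sigma$ be the sum of the growing terms in the termwise primitive of $e^{ht/2}\sqrt{1-xe^{-t}}$. There is a solution $\psi(t,x)$, entire in $x$, such that $\psi\sim e^{-ht/4-\Sigma}$ as $\Re t\to\infty$ in $|\Im t|<3\pi/h$. This asymptotic relation may be differentiated in $t$.
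\item The function $\sQ(x)=W(\psi,\chi)$ is entire of finite order, and of order less than $1$ if $h<2$. Its zeros are the eigenvalues $0<x_1<x_2<\cdots$. They obey the Bohr--Sommerfeld rule
\begin{equation}\label{BS}
e^{\theta_j}=\pi(2j-1)+\pi\nu/\eta+o(1).
\end{equation}
\item With $n_j=\int e^{(h-1)t}\psi(t,x_j)^2dt$, the diagonal of the Green function is
\begin{equation}\label{Green}
\sG_x(t)=\frac{\chi(t,x)\,\psi(t,x)}{\sQ(x)}=\sum_j\frac{\psi(t,x_j)^2}{n_j\,(x_j-x)} .
\end{equation}
\end{enumerate}

The functions $\psi_\pm(t)=\psi(t\pm2\pi i/h,q^{\pm2}x)$ also solve \eqref{ODE}, and they behave as $\mp ie^{-ht/4+\Sigma}$. Hence $W(\psi_\pm,\psi)=\pm2i$, and $\psi_++\psi_-=T(x)\,\psi$ for a function $T$ which is real on the real axis. Moreover $W(\psi_\pm,\chi)=e^{\mp i\pi\nu}\sQ(q^{\pm2}x)$. We define $z$ for $x>0$ by
\[
e^{iz}=e^{-2\pi i\nu}\,\frac{\sQ(q^2x)}{\sQ(q^{-2}x)},\qquad z\big|_{x=0}=-2\pi\nu .
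\]
Then
\begin{equation}\label{TQ}
1+e^{iz}=\frac{T(x)\,\sQ(x)}{W(\psi_-,\chi)},\qquad \frac{dz}{dx}(x_j)=\frac12\,T(x_j)\,n_j .
\end{equation}
For the second formula, write $\chi=\beta_j\psi$ at $x=x_j$. Then $W(\psi_-,\chi)=-2i\beta_j$, and $\sQ'(x_j)=-\beta_jn_j$ by \eqref{Green}.

The following proposition is the correspondence of \cite{DT99,BLZ01} in the form that we need. We include a proof valid for all $h>1$.

\begin{proposition}\label{odeim}
The sequence $(\theta_j)$ is the edge configuration with parameter $\nu$, and $z$ is its counting function.
\end{proposition}

\begin{proof}
By \eqref{BS}, $b=n-e^\theta/2\pi$ is bounded. We write the Hadamard product of $\sQ$ as an integral against $n$, and treat the two parts of $n$ separately. The part $e^\theta/2\pi$ contributes $(2\mu/h)(-x)^{h/2}/\sin\frac{\pi h}2$ to $\log\sQ$. It follows that
\begin{equation}\label{Had}
z=e^\theta-2\pi\nu-2\pi K_0b+\mathsf P(x),
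\end{equation}
where $\mathsf P$ is a polynomial without constant term, and $\mathsf P=0$ if $h<2$. It suffices to prove $|z-2\pi n|\le\pi$, because this forces $\mathsf P=0$ in all cases.

Let $h<2$. Then $K_0<0$ and $z'=-2\pi\sum_jK_0(\theta-\theta_j)>0$. The numbers $z(\theta_j)-\pi(2j-1)$ thus form a non-decreasing sequence of non-negative multiples of $2\pi$. By \eqref{BS}, the local averages of $b$ tend to $-\nu/2\eta$, so \eqref{Had} gives $z=e^\theta-\pi\nu/\eta+o(1)$. The sequence therefore tends to zero, and it vanishes identically.

Let $h>2$. By \eqref{TQ} it suffices to show that $T>0$ on $[0,\infty)$. We have $T(0)=2\cos\pi\nu>0$. Suppose that $T(x)=0$ for some $x>0$. Then $\psi_+$ is proportional to a real solution $\beta_+\chi_++\beta_-\chi_-$. For $k=1,2$, let $f_k$ be the restriction of this solution to the line $\Im t=-k\pi/h$, and let $j_k=\Im(\bar f_kf_k')$. Equation \eqref{ODE} gives
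\[
j_k'=x\sin(k\pi\eta)\,e^{(h-1)\Re t}\,|f_k|^2 ,
\]
which is positive for $k=1$ and negative for $k=2$. On both lines $\Re\Sigma\to-\infty$; for $k=1$ this comes from the second term of $\Sigma$. Hence $j_k(+\infty)=0$, and $j_1(-\infty)<0<j_2(-\infty)$. On the other hand, since $2p<h-1$, we have $j_k(-\infty)=-2p\beta_+\beta_-\sin k\pi\nu$. These two numbers cannot have opposite signs, which is a contradiction.
\end{proof}

\subsection{Solution of the linear equation}

For $0<\alpha<1$ we set
\begin{equation}\label{Fdef}
F(x)=\int_{\mathbb R}e^{h\alpha t/2}\,\sG_x(t)\,dt=\sum_j\frac{\rho_j}{x_j-x},\qquad
\rho_j=\frac1{n_j}\int_{\mathbb R}e^{h\alpha t/2}\,\psi(t,x_j)^2\,dt .
\end{equation}
For the potential $e^{kt}+p^2$, the diagonal of the Green function is $\frac2k$ times the product of the modified Bessel functions $I$ and $K$, of order $2p/k$, at the point $\frac2ke^{kt/2}$. Its integral against $e^{h\alpha t/2}$ is a standard Mellin transform. For $h\alpha<k$ it equals
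\begin{equation}\label{Jk}
\mathcal J(k)=\frac{(k/2)^{h\alpha/k}}{\sqrt\pi\,k^2}\;
\frac{\Gamma\big(\frac{h\alpha}{2k}\big)\,\Gamma\big(\frac12-\frac{h\alpha}{2k}\big)\,\Gamma\big(\frac{h(2\nu+\alpha)}{2k}\big)}{\Gamma\big(1+\frac{h(2\nu-\alpha)}{2k}\big)} .
\end{equation}
In particular $\sum_j\rho_j/x_j=F(0)=\mathcal J(h)$ is finite.

\begin{identity}\label{id-Y}
The bounded function
\begin{equation}\label{Ysol}
Y(\theta)=\frac{e^{i\pi\alpha}F(q^{-2}x)-e^{-i\pi\alpha}F(q^2x)}{2i\sin(\pi\alpha)\,F(0)}
\end{equation}
solves $(1+K_\alpha w)Y=1$, and
\begin{equation}\label{wY}
w_jY(\theta_j)=\frac{\rho_j}{k_\alpha F(0)\,x_j}.
\end{equation}
\end{identity}

\begin{proof}
A translation of $t$ gives
\[
e^{\mp i\pi\alpha}F(q^{\pm2}x)=\int_{\mathbb R\mp2\pi i/h}e^{h\alpha t/2}\,\frac{\chi\,\psi_\pm}{W(\psi_\pm,\chi)}\,dt .
\]
At $x=x_j$ the fraction equals $\pm\psi\psi_\pm/2i$. Between the contour and the real axis, this function is bounded at $-\infty$ and is $O(e^{-h\Re t/2})$ at $+\infty$. We may therefore move both contours to $\mathbb R$. The numerator of \eqref{Ysol} becomes
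\[
\frac i2\int_{\mathbb R}e^{h\alpha t/2}\,\psi\,(\psi_++\psi_-)\,dt=\frac i2\,T(x_j)\,n_j\,\rho_j=i\rho_j\,\frac{dz}{dx}(x_j),
\]
by \eqref{TQ}. This is \eqref{wY}. Inserting \eqref{wY} into $1-K_\alpha(wY)$ and using the series \eqref{Fdef}, we recover \eqref{Ysol}.
\end{proof}

We use the notation $\Gam=\Gamma(v|\omega)=\omega^{v/\omega-1/2}\,\Gamma(v/\omega)/\sqrt{2\pi}$.

\begin{theorem}\label{moments}
For all $h>1$ and $|\nu|<\min(\frac12,\eta)$, and whenever $E(\alpha,\nu)\ne0$,
\begin{align}
M_1(\alpha,\nu)&=\pi h\sqrt\eta\;\mu^{\frac\alpha{h-1}}\,
\frac{\Gamma(\alpha|2\eta)\,\Gamma(\alpha+2\nu|2\eta)}{\Gamma(\alpha+\eta|2\eta)\,\Gamma(2\eta+2\nu-\alpha|2\eta)}\;\Omega(\alpha,\nu),\label{M1}\\
M_2(\alpha,\nu)&=\pi\sqrt h\;\mu^{1-\alpha}\,
\frac{\Gamma(1-\alpha|2-2\eta)}{\Gamma(2-\eta-\alpha|2-2\eta)}\;\Omega(\alpha,\nu),\label{M2}
\end{align}
where
\[
\Omega(\alpha,\nu)=\frac{\Gamma(2-\alpha|2)\,\Gamma(1+\alpha|2)\,\Gamma(2+2\nu-\alpha|2)}{\Gamma(\alpha+2\nu|2)} .
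\]
\end{theorem}

\begin{proof}
Assume first that $h$ is irrational, $\nu>0$, $0<\alpha<1$ and $\alpha\neq\eta$. By Proposition~\ref{odeim} and Identity~\ref{id-Y}, $Y_{\alpha,\nu}=Y$.

We need the behaviour of $F(-x)$ as $x\to+\infty$. The potential $\mathsf V=e^{ht}+xe^{(h-1)t}+p^2$ is now positive. The Green function decreases when the potential increases, so comparison with the two Bessel potentials gives $\sG_{-x}\le C\,\mathsf V^{-1/2}$. This bound justifies the use of dominated convergence in both of the following cases.

If $\alpha<\eta$, we translate $t$ by $-\log x/(h-1)$. The potential tends to $e^{(h-1)t}+p^2$, so that
\[
F(-x)\sim f_*\,x^{h\zeta_*/2},\qquad\zeta_*=-\frac\alpha{h-1},\qquad f_*=\mathcal J(h-1).
\]
If $\alpha>\eta$, we translate $t$ by $\log x$. The potential becomes $x^h(e^{ht}+e^{(h-1)t})+p^2$, and $2\sqrt{\mathsf V}\,\sG_{-x}\to1$ pointwise. Euler's beta integral gives the same behaviour with
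\[
\zeta_*=\alpha-1,\qquad f_*=\frac1{2\sqrt\pi}\,\Gamma\Big(-\frac{h\zeta_*}2\Big)\,\Gamma\Big(\frac{1+h\zeta_*}2\Big).
\]

For $h\zeta_*/2<s<0$ we have
\[
\int_0^\infty F(-x)\,x^{-s-1}dx=-\frac\pi{\sin\pi s}\sum_j\rho_j\,x_j^{-1-s}.
\]
By \eqref{wY}, the series on the right at $s=h\zeta/2$ is proportional to the series in \eqref{MW}. Letting $\zeta$ decrease to $\zeta_*$, we find
\[
M(\alpha,\nu;\zeta_*)=\pi\,\upsilon\,\Big(\frac{4\mu}h\Big)^{-\zeta_*}\,\frac{f_*\cos(\pi h\zeta_*/2)}{\mathcal J(h)\,\sin\pi\alpha},
\]
where $\upsilon=h-1$ in the first case and $\upsilon=1$ in the second. With \eqref{Jk} and the reflection formula for $\Gamma$, this is \eqref{M1} and \eqref{M2}.

By Proposition~\ref{edgeprop} and the Fredholm series, $M_1$ and $M_2$ are jointly meromorphic in $(\alpha,\nu)$, and they are continuous in $h$ where $E\ne0$. The formulas therefore extend to the stated range.
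\end{proof}

\section{Computation of the amplitudes}

We now solve the difference equations and prove Theorem~\ref{main}. Write $u=e^{-t}$ and
\[
\Reg f=\frac{d}{ds}\Big(\frac1{\Gamma(s)}\int_0^\infty t^{s-1}f(t)\,dt\Big)\Big|_{s=0}.
\]
Lerch's formula reads $\log\Gamma(v|\omega)=\Reg\big(u^v/(1-u^\omega)\big)$, and $\Reg u^v=-\log v$. If $f$ is regular at $0$, then
\begin{equation}\label{Regrule}
\Reg f=\int_0^\infty\big(f(t)-f(0)e^{-2t}\big)\frac{dt}t-f(0)\log2,\qquad
\Reg\big(f(t)-f(kt)\big)=f(0)\log k .
\end{equation}

\subsection{Solution of the difference equations}

\begin{theorem}\label{amplitude}
Let
\[
P=\frac{u^\eta}{(1+u)(1+u^\eta)(1+u^{1-\eta})}-\frac{u^{2\eta}\,(u^{2\nu_-}+u^{2\nu_+})}{(1-u^{2\eta})(1-u^2)} .
\]
For $\alpha\in J$,
\begin{equation}\label{Cexact}
\cC(\alpha)=\mu^{-2g(\alpha)}\exp\Reg\Big[P\,\big(u^\alpha+u^{2-2\eta-\alpha}-1-u^{2-2\eta}\big)\Big].
\end{equation}
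Where the integral diverges at $t=\infty$, the right-hand side is defined by analytic continuation in $\alpha$.
\end{theorem}

\begin{proof}
By continuity we may assume that $h$ is irrational and that $|\nu_\pm|<\frac12$. We apply Lerch's formula to Theorem~\ref{moments}. The explicit poles at $\alpha=0$ and $\alpha=1$ are extracted first, and they account for the minus signs. The result is
\begin{align*}
-\frac{M_1(\alpha,\nu_-)}{M_1(-\alpha,\nu_+)}&=\mu^{\frac{2\alpha}{h-1}}\exp\Reg\Big[\Big(\frac{u-u^\eta}{(1+u)(1+u^\eta)}+\frac{(u^{2\eta}-u^2)(u^{2\nu_-}+u^{2\nu_+})}{(1-u^{2\eta})(1-u^2)}\Big)(u^\alpha-u^{-\alpha})\Big],\\
-\frac{M_2(\alpha,\nu_-)}{M_2(2-\alpha,\nu_+)}&=\mu^{2-2\alpha}\exp\Reg\Big[\Big(\frac{u^{-\eta}-1}{(1+u)(1+u^{1-\eta})}-\frac{u^{2\nu_-}+u^{2\nu_+}}{1-u^2}\Big)(u^\alpha-u^{2-\alpha})\Big].
\end{align*}
These are identities between explicit functions. They are checked for $\nu_\pm\geq1$, where all integrals converge, and continued analytically.

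The two large parentheses equal $P\,(u^{2-2\eta}-1)$ and $P\,(u^{-2\eta}-1)$. Hence the right-hand side of \eqref{Cexact} satisfies \eqref{sh1} and \eqref{sh2}.

The ratio of the two sides of \eqref{Cexact} is thus a meromorphic function on $J$ which is invariant under both shifts. When the endpoints of $J$ are identified, the two shifts together form the rotation by $2/h$ of a circle of length $2$. Its orbits are dense, so the ratio is constant. It equals $1$ at $\alpha=0$.
\end{proof}

\subsection{The transverse form factor}

Here $\nu_\pm=\eta/2$, and \eqref{Cexact} shows that $\cC(\eta)\neq0$. We split the measure in \eqref{rep-o} into its left and right parts, as in the proof of Proposition~\ref{shift}.

In \eqref{cstrip} we may take $c<\eta$. The right part then contributes $O(e^{(2c-1-\eta)\ell})=o(e^{(\eta-1)\ell})$. In the left part we use that $\pi e^{(1-\eta)\ell}s_\eta(\ell-\theta)$ tends to $e^{(1-\eta)\theta}$. By dominated convergence, the integral in \eqref{rep-o} is asymptotic to $\pi^{-1}(2L)^{\eta-1}M_2(\eta,\eta/2)$.

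We insert \eqref{M2} and \eqref{Cexact}, and use $2g(\eta)+\eta-1=-\eta/2$ together with $2\sin\frac\gamma2=1/\big(\Gamma(1-\eta|2)\Gamma(1+\eta|2)\big)$. This gives
\[
\cF(\sigma^-_n)\sim\sqrt h\,\Big(\frac\mu{2L}\Big)^{\eta/2}e^{\Reg f},
\]
with
\[
f=P\,\big(u^\eta+u^{2-3\eta}-1-u^{2-2\eta}\big)+\frac{u^{1-\eta}}{1+u^{1-\eta}}+\frac{u^{2-\eta}+u^2-u^{2\eta}-u^{1-\eta}}{1-u^2}.
\]
Reducing to a common denominator in the variables $u^\eta$ and $u^{1-\eta}$, one finds
\[
f(t)=-f_1(t/2)+\Big(\frac{u^{1-\eta}}{1+u^{1-\eta}}-\frac u{1+u}\Big)+f_2(t)-f_2(2t),
\]
where
\[
f_1(t)=\frac{\sinh\eta t}{2\sinh t\,\cosh(1-\eta)t},\qquad f_2(t)=\frac{u-u^\eta}{1-u}.
\]
By \eqref{Regrule},
\[
\Reg f=-\int_0^\infty\Big(f_1(t)-\frac\eta2e^{-2t}\Big)\frac{dt}t+\frac12\log h+(\eta-1)\log2 .
\]
Therefore
\[
\cF(\sigma_n^-)\sim\frac h2\Big(\frac{2\mu}L\Big)^{\eta/2}\exp\Big\{-\int_0^\infty\Big(f_1(t)-\frac\eta2e^{-2t}\Big)\frac{dt}t\Big\},
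\]
which is \eqref{res-x}.

\subsection{The overlap of twisted states}

Here $\nu_\pm=\pm\alpha/2$. Suppose first that $\alpha<\eta$, so that $\pm\alpha\in J$. Multiplying the two expressions in \eqref{rep-e} eliminates $X$, and \eqref{Cexact} gives
\[
\cF(1)\sim\Big(\frac\mu{2L}\Big)^{\frac{\alpha^2}{2\eta}}\exp\Reg\Big[f_3(t)-\frac{\sinh^2\alpha t\,\cosh(1-\eta)t}{\sinh t\,\sinh\eta t}\Big],
\]
where
\[
f_3(t)=(\cosh\alpha t-1)\cosh\big((1-\eta)t\big)\left(\frac1{4\cosh\frac t2\cosh\frac{\eta t}2\cosh\frac{(1-\eta)t}2}+\frac1{\sinh t\,\sinh\eta t}\right).
\]
We have $f_3(0)=\alpha^2/2\eta$ and
\[
f_3(2t)-\frac{\sinh^2\alpha t\,\cosh(1-\eta)t}{\sinh t\,\sinh\eta t}=-\frac{\sinh^2\alpha t}{2\sinh t\,\sinh\eta t\,\cosh(1-\eta)t}.
\]
Each of the two rules \eqref{Regrule} produces a factor $2^{\alpha^2/2\eta}$, and we obtain \eqref{res-o}.

To reach the remaining values of $\alpha$ we need the behaviour of $X$. Equation \eqref{NLIE} of the appendix gives
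\[
z'\,(d\theta-w_L)=(1+K_0)\Big(\frac{L\,d\theta}{\cosh\theta}-2\pi\sum_j\delta_{\theta_j}\Big).
\]
The first moment of the right-hand side is $-4\pi\eta\sum_j\theta_j$. By \eqref{contour}, the left and right parts of the left-hand side have masses $2\pi\nu_-$ and $2\pi\nu_+$, up to exponentially small terms. Hence
\[
-4\pi\eta\sum_j\theta_j=2\pi\alpha\,\ell+\varkappa(\nu_-)-\varkappa(\nu_+)+o(1),
\]
where $\varkappa(\nu)=\int\theta\,z'(d\theta-w)$ is computed on the edge configuration. It is continuous in $\nu$, and real analytic in the interior of its range. In particular
\begin{equation}\label{Xlim}
(2L)^{\alpha/h\eta}\,X^2\longrightarrow\exp\frac{\varkappa(\nu_+)-\varkappa(\nu_-)}{2\pi h\eta}.
\end{equation}
By the first expression in \eqref{rep-e}, $(2L)^{\alpha^2/2\eta}\cF(1)$ converges to the product of this limit and $\cC(\alpha)$. The product is positive and real analytic for $0\le\alpha<\min(1,2\eta)$. Thus \eqref{res-o} holds on the whole of this interval.

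\subsection{The longitudinal form factor}

Let $\eta>\frac12$, and let $\Phi(\alpha,\phi)$ be the ratio $\cG_L(\alpha)/\cG_L(0)$ at twist $\phi$. It is real and analytic near $\phi=\pi$. By \eqref{rep-e} and the periodicity in $\alpha$,
\[
\Phi(1,\pi)=0,\qquad\Phi(2-\phi/\pi,\phi)=\pm X^4\,\Phi(\phi/\pi,\phi).
\]
Differentiating the second relation at $\phi=\pi$ eliminates $\partial_\phi\Phi$. We obtain
\[
\cF(\sigma_n^z)=2X^2\,\Big|\frac d{d\phi}\Phi(\phi/\pi,\phi)\Big|_{\phi=\pi}=\frac4\pi\,\frac{X^2}{|1\mp X^4|}\,\big|\partial_\alpha\Phi(1,\pi)\big| .
\]
By \eqref{Xlim}, $X\to0$. Since \eqref{Cdef} is locally uniform, $(2L)^{-2g(1)}\partial_\alpha\Phi(1,\pi)\to\cC'(1)$.

Near $(\alpha,\nu_-)=(1,-\frac12)$, the function \eqref{Cexact} is $2+2\nu_--\alpha$ times a regular non-vanishing function. On the line $\nu_-=-\alpha/2$ this factor equals $2(1-\alpha)$. Consequently $L^{1/2\eta}\cF(\sigma^z_n)$ converges to $2/\pi$ times the limit, as $\alpha\uparrow1$, of the constant in \eqref{res-o} divided by $1-\alpha$.

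To compute this limit, subtract $e^{-2(1-\alpha)t}-e^{-2t}$ from the integrand of \eqref{res-o}. This extracts the factor $1-\alpha$. Then use $\sinh t-2\sinh\eta t\cosh(1-\eta)t=-\sinh(2\eta-1)t$. The result is
\[
\cF(\sigma_n^z)\sim\frac2\pi\Big(\frac{2\mu}L\Big)^{\frac1{2\eta}}\exp\left\{\frac12\int_0^\infty\!\Big(\frac{\sinh(2\eta-1)t}{\sinh\eta t\,\cosh(1-\eta)t}-\frac{2\eta-1}\eta e^{-2t}\Big)\frac{dt}t\right\},
\]
which is \eqref{res-z}. This completes the proof of Theorem~\ref{main}.

\appendix

\section{Properties of the Bethe roots}

In this appendix we prove Propositions~\ref{roots} and \ref{edgeprop}. The continuation argument follows Yang and Yang \cite{YY66}. The condensation of the roots was established in \cite{Koz18}, but here we need to control the individual roots at the edges.

Write $K=K_0$ and define $G$ by $1-G=(1+K)^{-1}$. The kernel $G$ is holomorphic and exponentially decaying in a strip, and its integral is $1-1/2\eta$. For $\gamma>\pi/2$ we have $K<0$. For $\gamma<\pi/2$ the kernel $K$ is positive definite, and
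\[
\hat G(\zeta)=\hat s_0(\zeta)\,\frac{\sin\frac\pi2(h-2)\zeta}{\sin\frac\pi2(h-1)\zeta}.
\]
The last fraction is then the transform of a positive function. Hence
\begin{equation}\label{Gineq}
G(\theta)-|G'(\theta)|\ge c\,e^{-3|\theta|}\qquad(\gamma<\pi/2),
\end{equation}
because the same inequality holds for $s_0$.

Let $n$ count the roots up to $\theta$, and put $Z=2L\arctan e^\theta$, $b=n-Z/2\pi$ and $S=z-2\pi n$. Differentiating \eqref{zdef} and using \eqref{basic} gives $z'=(1+K)Z'-2\pi Kn'$. Therefore
\begin{equation}\label{NLIE}
z=Z-2\pi\nu_--2\pi Kb=Z-\pi\nu_-/\eta+GS .
\end{equation}
The second form is the equation of \cite{KBP91,DdV95}. Both forms hold for an edge configuration, with $Z=e^\theta$.

\subsection{Proof of Proposition~\ref{roots}}

Call a solution of \eqref{BE} \emph{regular} if $z'(\theta_j)>0$ and $z$ meets $\pi+2\pi\mathbb Z$ only at the roots. A regular solution has $|S|\le\pi$. At $\gamma=\pi/2$ we have $K=0$, and the solution is regular.

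The Jacobian matrix of \eqref{BE} is $\delta_{jk}z'(\theta_j)+2\pi K(\theta_j-\theta_k)$. It is positive definite at a regular solution: for $\gamma\le\pi/2$ because $K$ is positive semi-definite, and for $\gamma>\pi/2$ by diagonal dominance. Regular solutions can therefore be continued locally, and they remain regular as long as $|\nu_\pm|<\frac12$. We must show that a limit of regular solutions is regular. This follows from two estimates, which use only \eqref{NLIE} and $|S|\le\pi$. They are locally uniform in the parameters, and by reflection it suffices to treat the left end.

\medskip
\emph{The first root satisfies $\theta_1\ge-\ell-C$.} By \eqref{NLIE}, $b$ and $z'-Z'$ are bounded uniformly in $L$. In particular, roots cannot collide. Suppose that, along some sequence of solutions, exactly $r\ge1$ roots satisfy $\theta_j+\ell\to-\infty$. The number $r$ is finite because $b$ is bounded. For these roots, \eqref{NLIE} gives
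\[
\pi(2j-1)=-2\pi\nu_--2\pi\sum_{k\le r}\int_{-\infty}^{\theta_j-\theta_k}K+o(1).
\]
We sum over $j\le r$ and use that $K$ is even with integral $2\eta-1$. This gives $\nu_-=-r\eta$, contrary to $|\nu_-|<\eta$.

\medskip
\emph{The counting function is monotone where it needs to be.} For $\gamma\ge\pi/2$, \eqref{zdef} shows that $z'>0$ everywhere. Let $\gamma<\pi/2$, so that $G>0$. Equation \eqref{NLIE} with $S\ge-\pi$ gives $z>-\pi$. At a point $\theta\le0$ where $z\ge\pi$, it gives
\[
G(\pi-S)\le Z-\frac{\pi(1+2\nu_-)}{2\eta}.
\]
We also have $z'\ge Z'-|G'|(\pi-S)\ge Z'-\pi$ and $Z'=L\sin(Z/L)\ge2Z/\pi$. Thus $z'>0$ if $Z\ge2\pi$. If $Z<2\pi$, we use
\[
z'\ge-\frac{Z^3}{6L^2}+\frac{\pi(1+2\nu_-)}{2\eta}+(G-|G'|)(\pi-S).
\]
The first root lies at a bounded distance from $-\ell$, and $S$ is close to $-\pi$ just to its right. By \eqref{Gineq}, the last term is therefore at least $cZ^3$. The constant $c$ degenerates only as $\gamma\to\pi/2$, and there the middle term is bounded below because $|\nu_-|<\eta$. Hence $z'>0$ for large $L$.

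\medskip
These estimates prove that the regular solution extends to the whole range of parameters. The vector $\ket\Psi$ is non-zero by \eqref{norm} and the positivity of the Jacobian matrix. In the odd case the roots are symmetric, by local uniqueness.

Finally, consider the odd case, or the even case with $\phi=0$. After conjugation by $\prod_n\sigma^z_{2n}$, the Perron--Frobenius theorem shows that the ground state of the sector is simple for every $\gamma$. It equals $\ket\Psi$ at the free-fermion point, and hence for every $\gamma$ by continuity. \qed

\subsection{Proof of Proposition~\ref{edgeprop}}

The two estimates above apply to edge configurations as well, and for $\gamma>\pi/2$ one has $z'=-2\pi\sum_jK(\theta-\theta_j)>0$. Thus $\theta_1\ge-C$ and $z'(\theta_j)>0$.

By \eqref{NLIE}, $z-Z$ is holomorphic and uniformly bounded in a strip. By Montel's theorem, the functions $z(\theta-\ell)$ of the lattice have convergent subsequences, and every limit comes from an edge configuration. The even case thus provides an edge configuration for every admissible $\nu$.

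\medskip
\emph{The measure $m$.} Take $T$ large and different from the roots. Then $\Re z'\ge c\,e^{\Re\theta}$ for $\Re\theta\ge T$ and $|\Im\theta|\le\delta$. Let $\mathcal L_\pm$ run from $T$ to $T\pm i\delta$ and then horizontally to the right. For $f$ holomorphic with at most exponential growth, the residue theorem gives
\begin{equation}\label{contour}
\int_T^\infty f\,(w-d\theta)=-\sum_\pm\int_{\mathcal L_\pm}\frac{f\,d\theta}{1+e^{\mp iz}},\qquad
\int_T^\infty fS\,d\theta=\sum_\pm\mp i\int_{\mathcal L_\pm}f\log(1+e^{\pm iz})\,d\theta .
\end{equation}
On the horizontal parts, $|e^{\pm iz}|\le\exp(-c\,e^{\Re\theta})$. This proves the first item. On the lattice we use the same contours between $-\ell+T$ and $\ell-T$, and split them at $\Re\theta=0$. The second item will therefore follow from uniqueness.

\medskip
\emph{Uniqueness.} By \eqref{contour}, $GS=O(e^{-c\theta})$ at $+\infty$. Two edge configurations with the same $\nu$ thus satisfy $\theta_j-\tilde\theta_j=O(j^{-1-c})$. The function $v=n-\tilde n$ is then bounded and integrable, and $z-\tilde z=-2\pi Kv$.

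The case $\gamma=\pi/2$ is immediate. For $\gamma<\pi/2$, note that $v$ is integer valued and $|S|,|\tilde S|\le\pi$, so that $v\,(z-\tilde z)\ge0$. Hence $\int v\,Kv\le0$, and $v=0$.

For $\gamma>\pi/2$ we use a maximum principle, as in \cite{Avi04}. The equations for the roots read
\[
\pi(2j-1)=-2\pi\nu+2\pi\sum_k\int_{-\infty}^{\theta_j-\theta_k}|K| .
\]
Suppose that $\theta_j-\tilde\theta_j$ has a positive maximum at the index $j$. Then $\theta_j-\theta_k\ge\tilde\theta_j-\tilde\theta_k$ for all $k$, with strict inequality for large $k$. This contradicts the $j$-th equation. Exchanging the two configurations, we conclude that they coincide.

Uniqueness and compactness also give the continuity in $(\gamma,\nu)$.

\medskip
\emph{Injectivity.} Let $y+K(wy)=0$, with $y\in\cX_c$ and $c$ small. Then $y=G\big((1-w)y\big)$, so $y$ decays exponentially at $+\infty$ by the first item. The sequence $v_j=w_jy(\theta_j)$ is therefore summable. For $\gamma\le\pi/2$, the identity
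\[
\sum_j|v_j|^2/w_j+\sum_{j,k}\bar v_j\,K(\theta_j-\theta_k)\,v_k=0
\]
gives $v=0$. For $\gamma>\pi/2$ the equation reads $\sum_k|K(\theta_j-\theta_k)|(v_j-v_k)=0$, and the maximum principle gives $v=0$. In both cases $y=0$.

\medskip
\emph{Analyticity.} We regard the second form of \eqref{NLIE} as an equation for $z-e^\theta\in\cX_0$. The part of $GS$ coming from $\theta>T$ is a holomorphic function of this unknown, by \eqref{contour}. So is the remaining part, which involves only $z$ and finitely many simple roots. The derivative of the equation is
\[
1-G(1-w)=(1+K)^{-1}(1+Kw).
\]
The operator $1+Kw$ is a compact perturbation of the invertible operator $1+K\mathbf 1_+$, and it is injective. Hence it is invertible. The implicit function theorem gives a solution which is analytic in $\nu$. For nearby real $\nu$ this solution is an edge configuration, and so it is the unique one. \qed

\end{document}
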